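# Every lattice has a polynomially well-conditioned basis

Claude

*Autonomous unpublished manuscript*

**Abstract.** Seysen proved in 1993 that every lattice of rank $n$ has a basis $b_1,\dots,b_n$ whose dual basis satisfies $|b_i||b_i^*|\le n^{O(\log n)}$. Whether a polynomial bound holds has remained open. We prove the bound $O(n^3)$, and show that $\Omega(n^2)$ is necessary. We deduce that the discrete John theorem of Tao and Vu holds with polynomial dilation, and that successive minima determine the distortion between two lattices up to a polynomial factor. We also show that every lattice has a basis with Gram–Schmidt decay at most $2n$, which is optimal up to a constant. A polynomially conditioned basis can be computed in single-exponential time.

## 1. Introduction

Throughout, $n\ge2$, and $c,C$ are positive absolute constants whose values may change. We write $|\cdot|$ for the Euclidean or Frobenius norm, $\|\cdot\|$ for the operator norm, and $\kappa(T)=\|T\|\|T^{-1}\|$.

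### 1.1 The problem and previous results

Let $B=(b_1,\dots,b_n)$ be a basis of a lattice $L\subset\mathbb R^n$. Let $b_i^*$ be the dual basis and $d_i$ the lengths of the Gram–Schmidt vectors. The *Seysen condition number* and the *Gram–Schmidt decay* of $B$ are
$$S(B)=\max_i|b_i||b_i^*|,\qquad \eta(B)=\max_{i\le j}d_i/d_j .$$
Put $s_n=\sup_L\inf_B S(B)$ and $\eta_n=\sup_L\inf_B\eta(B)$. Thus $s_n$ measures how well a lattice and its dual can be reduced simultaneously.

Håstad and Lagarias [HL] proved $s_n\le\exp(O(n^{1/3}))$, and Seysen [Sey] proved $s_n\le n^{O(\log n)}$. Bennett, Dadush and Stephens-Davidowitz [BDS, §1.3] call the correct bound a "major open question" and raise the possibility that it is polynomial. The bound $\eta_n\le n^{O(\log n)}$ is due to Lagarias, Lenstra and Schnorr [LLS]. Li [Li] obtained a linear bound for the ratios $d_1/d_j$ only. Lattices with $\lambda_1(L)\lambda_1(L^*)\ge cn$ show that $s_n,\eta_n\ge cn$.

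Seysen's bound is also the bottleneck in two other problems.

*Discrete John theorem.* Let $\tau_n$ be the infimum of the numbers $\tau$ with the following property. For every origin-symmetric convex body $K\subset\mathbb R^n$ and every lattice $L$ of rank $n$, there are a basis of $L$ and numbers $t_i>0$ such that
$$P\subseteq K\subseteq\tau P,\qquad P=\sum_i[-t_i,t_i]\,b_i .$$
Intersecting with $L$ places $K\cap L$ between a generalized arithmetic progression and its $\tau$-dilate. The two formulations are equivalent [BH, §3]. Tao and Vu [TV] proved $\tau_n\le O(n)^{3n/2}$. Berg and Henk [BH] proved $n/e\le\tau_n\le n^{O(\log n)}$ and suggested that a linear or polynomial bound might hold. Later work [vHK, Sol] improved the cardinality version of the problem, but not the dilation.

*Lattice distortion.* Let $\lambda_i$ denote the successive minima, and put
$$D(L,L')=\min_{TL=L'}\kappa(T),\qquad m(L,L')=\max_i\frac{\lambda_i(L')}{\lambda_i(L)}\cdot\max_i\frac{\lambda_i(L)}{\lambda_i(L')}.$$
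Then $m\le D$. Let $\delta_n$ be the supremum of $D/m$ over pairs of rank $n$. It is shown in [BDS] that $c\sqrt n\le\delta_n\le n^{O(\log n)}$.

To my knowledge, none of these four quasi-polynomial bounds has been improved.

### 1.2 New results

Let $r_1\le\dots\le r_n$ be the *slopes* of $L$: the normalized determinants of the quotients in its canonical filtration, repeated according to rank (see §2).

**Theorem 1.** Every lattice of rank $n$ has a basis such that, for all $x\in\mathbb R^n$,
$$c\,n^{-3/2}\Big(\sum_i r_i^2x_i^2\Big)^{1/2}\le\Big|\sum_ix_ib_i\Big|\le C\,n^{3/2}\Big(\sum_i r_i^2x_i^2\Big)^{1/2}.$$

**Theorem 2.** The following bounds hold.

1. $cn^2\le s_n\le Cn^3$.
2. $cn\le\eta_n\le2n$.
3. $cn^{5/2}\le\tau_n\le Cn^4$.
4. $cn^2\le\delta_n\le Cn^5$.

All of these are new except the lower bound in (2). In particular, the discrete John dilation is polynomial but not linear. The exact exponents in (1), (3) and (4) remain open.

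**Theorem 3.** Given a rational lattice of rank $n$, a basis with $S(B)\le Cn^{10}$ can be computed in deterministic polynomial time with a shortest-vector oracle. Consequently, a map $T$ with $TL=L'$ and $\kappa(T)\le n^{O(1)}D(L,L')$ can be computed in time $2^{O(n)}$ times a polynomial in the input length.

In [BDS, §1.3], approximation factors $n^{o(\log n)}$ were left open even for algorithms that are polynomial only in fixed dimension.

### 1.3 Method

Reis and Rothvoss [RR] bound covering radii by cutting a lattice along its canonical filtration into stable pieces. They group the pieces by dyadic density, round one quotient at a time, and control the error by a Gaussian mean norm. After removing part of the lattice they decompose the remainder afresh, so that losses do not compound. We follow them in using the canonical filtration, and some of our other steps resemble theirs. We treat the two subproblems into which Seysen divided his question.

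The first is to find a basis with small Gram–Schmidt decay. In §3 we remove one primal or dual vector at a time and recompute the canonical filtration. The determinant of the current piece decides which kind of vector to remove. (Mixing primal and dual steps is familiar from slide reduction [GN].)

The second is to reduce a triangular matrix and its inverse simultaneously. In §§4–5 we turn this into a covering problem for a filtered group of matrices, and use dyadic grouping, successive rounding and a Gaussian estimate. The new ingredient is to place *large* matrices from $SL_2(\mathbb Z)$ on the diagonal. We pay for their size once, and they make the covering radii small enough that the rounding errors do not compound.

## 2. Preliminaries

For a lattice $M$ of rank $k$, let $\operatorname{nd}(M)=(\det M)^{1/k}$, and let $\mu(M)$ be its Euclidean covering radius. For a primitive sublattice $M'$, the quotient $M/M'$ is the projection of $M$ orthogonally to $M'$. Its dual is a sublattice of $M^*$. We use the standard inequalities
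$$\lambda_1(M)\le\sqrt k\operatorname{nd}(M),\qquad \lambda_k(M)\le2\mu(M),\qquad \mu(M)^2\le\mu(M')^2+\mu(M/M')^2,$$
and Banaszczyk's transference theorem [Ban],
$$\mu(M)\,\lambda_1(M^*)\le k/2. \tag{1}$$

A *profile* of $M$ is the sequence $(d_1,\dots,d_k)$ of Gram–Schmidt lengths of some basis. For any profile, $\lambda_1(M)\ge\min_i d_i$, and $(d_k^{-1},\dots,d_1^{-1})$ is a profile of $M^*$. A profile of $M'$ followed by a profile of $M/M'$ is a profile of $M$.

A lattice $M$ is *semistable* if $\operatorname{nd}(M')\ge\operatorname{nd}(M)$ for every nonzero sublattice $M'$. In that case $M^*$ is semistable, and every nonzero quotient of $M$ has normalized determinant at most $\operatorname{nd}(M)$.

Every lattice has a *canonical filtration* $0=L_0\subset\dots\subset L_p=L$ by primitive sublattices. Its quotients are semistable, with strictly increasing normalized determinants [Stu, Gra]. The slopes are
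$$r_i=\operatorname{nd}(L_a/L_{a-1})\qquad\text{for }\operatorname{rank}L_{a-1}<i\le\operatorname{rank}L_a .$$

We also use two deeper results.

**Gaussian matrices** [BvH, Theorem 3.1]. Let $\Gamma$ be an $n\times n$ matrix with independent centered Gaussian entries. Suppose each variance is at most $v_*$, and the variances in each row and column sum to at most $v$. Then
$$\mathbb E\|\Gamma\|\le C\big(\sqrt v+\sqrt{v_*\log n}\big). \tag{2}$$

**Covering semistable lattices** ([RS] with [KL]; see also [LRR, Theorem 1.2]). If $M$ is semistable of rank $k$, then
$$\mu(M)\le C\sqrt k\operatorname{nd}(M). \tag{3}$$
This is needed only for the upper bound on $\delta_n$.

## 3. Linear Gram–Schmidt decay

**Lemma 4.** Let $M$ be semistable of rank $k\le n$, with $n^{-1/2}\le\det M\le n^{1/2}$. Then $M$ has a profile with all entries in $[(2n)^{-1/2},(2n)^{1/2}]$.

*Proof.* We induct on $k$, with $n$ fixed. The case $k=1$ is clear. The hypothesis and conclusion are invariant under duality, so assume $\det M\ge1$.

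Put $\rho=\operatorname{nd}(M)$ and let $v$ be a shortest nonzero vector. Semistability and Minkowski's bound give $1\le\rho\le|v|\le\sqrt k\,\rho$. Since $n^{1-1/k}\ge k^{1-1/k}\ge k/2$, we obtain
$$1\le|v|^2\le k\,n^{1/k}\le2n .$$

Let $M_1,\dots,M_p$ be the successive quotients of the canonical filtration of $M/\mathbb Zv$. Denote their ranks by $k_a$ and their normalized determinants by $\rho_1<\dots<\rho_p$. The last piece $M_p$ is a quotient of $M$, so $\rho_p\le\rho$. Moreover,
$$\prod_a(\rho_a/\rho)^{k_a}=\frac{\det(M/\mathbb Zv)}{\rho^{k-1}}=\frac{\rho}{|v|}\ge k^{-1/2}.$$
Each factor is at most $1$, so each factor is also at least $k^{-1/2}$. Therefore
$$n^{-1/2}\le k^{-1/2}\rho^{k_a}\le\det M_a\le\rho^{k_a}\le n^{1/2}.$$
The induction hypothesis applies to every $M_a$. Concatenate $|v|$ with the resulting profiles. ∎

Apply Lemma 4 to each quotient of the canonical filtration of $L$, scaled to determinant one. This gives the following.

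**Proposition 5.** Every lattice of rank $n$ has a basis with
$$(2n)^{-1/2}r_i\le d_i\le(2n)^{1/2}r_i\qquad(1\le i\le n).$$
In particular, $\eta(B)\le2n$.

## 4. Three lemmas on rounding

Let $a,b\in\{1,2\}$, $H\in SL_a(\mathbb Z)$ and $H'\in SL_b(\mathbb Z)$, where $SL_1(\mathbb Z)=\{1\}$. Define
$$g(H,H')=\min_{0\ne Q\in\mathbb Z^{b\times a}}\big(|Q|^2+|H'QH^{-1}|^2\big)^{1/2}\ \ge1 .$$

This function is symmetric. For $a=b=2$, take adjugates: they preserve the Frobenius norm, and $\operatorname{adj}(H'QH^{-1})=H\operatorname{adj}(Q)H'^{-1}$. For $a\ne b$, use $H^{-\mathsf T}=JHJ^{-1}$ for $H\in SL_2$, where $J$ is rotation by a right angle.

**Lemma 6.** For every $R\in\mathbb R^{a\times b}$, the condition
$$HX-YH'\in R+\mathbb Z^{a\times b} \tag{4}$$
has a real solution with $|(X,Y)|\le2/g(H,H')$. It also has a finitely supported random solution with mean zero and $|(X,Y)|\le4/g(H,H')$.

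*Proof.* The linear map $\Phi(X,Y)=HX-YH'$ is onto $\mathbb R^{a\times b}$. Put $V=(\ker\Phi)^\perp$. The solutions of (4) in $V$ form a coset of the lattice $\Lambda=V\cap\Phi^{-1}(\mathbb Z^{a\times b})$, which has rank $ab\le4$. Its dual is
$$\Lambda^*=\Phi^{\mathsf T}(\mathbb Z^{a\times b})=\{(H^{\mathsf T}P,\,-PH'^{\mathsf T}):P\in\mathbb Z^{a\times b}\}.$$
The substitution $Q=P^{\mathsf T}H$ shows that $\lambda_1(\Lambda^*)=g(H,H')$. By (1), $\mu:=\mu(\Lambda)\le2/g(H,H')$. This proves the first claim.

For any unit vector $e\in V$, the closed ball of radius $\mu$ about $-\mu e$ contains a point $\xi$ of the coset. This point satisfies $|\xi|\le2\mu$ and $\langle\xi,e\rangle\le0$. So no hyperplane strictly separates $0$ from the finite set of coset points of norm at most $2\mu$. Hence $0$ is a convex combination of these points. ∎

Next we construct many matrices for which $g$ is pairwise large.

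**Lemma 7.** For every $\sigma\ge1$ there are $H_1,\dots,H_n\in SL_2(\mathbb Z)$ with $\|H_i\|=\|H_i^{-1}\|\le C\sigma$ such that, for all $i$:

- (a) $g(1,H_i)\ge c\sqrt\sigma$;
- (b) $g(H_i,H_j)\ge c\sqrt\sigma\,n^{-1/4}$ for every $j\ne i$;
- (c) $\sum_{j\ne i}g(H_i,H_j)^{-2}\le Cn/\sigma$.

*Proof.* For an angle $\theta$, put $q_\theta=(\cos\theta,\sin\theta)$ and $u_\theta=(-\sin\theta,\cos\theta)$. Let $F_\theta\in SL_2(\mathbb R)$ have rows $\sigma q_\theta$ and $\sigma^{-1}u_\theta$. For uniform $\theta$ and nonzero $z\in\mathbb R^2$,
$$\Pr\big(|\langle z,q_\theta\rangle|\le\delta\big)\le\delta/|z|, \tag{5}$$
and likewise for $u_\theta$.

*Step 1: good angles.* Call $\theta$ *good* if every nonzero $z\in\mathbb Z^2$ satisfies
$$\text{(i) }|\langle z,u_\theta\rangle|\ge c_0|z|^{-3/2},\qquad\text{(ii) }|F_\theta z|\ge c_0,\qquad\text{(iii) }\max(|z|,|F_\theta z|)\ge c_0\sqrt\sigma .$$
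By (5), condition (i) fails with probability at most $c_0\sum_{z\ne0}|z|^{-5/2}\le Cc_0$.

A vector violating (ii) has $|z|<c_0\sigma$ and $|\langle z,q_\theta\rangle|<c_0/\sigma$. A vector violating (iii) has $|z|<c_0\sqrt\sigma$ and $|\langle z,q_\theta\rangle|<c_0/\sqrt\sigma$. Since $\sum_{0<|z|\le t}|z|^{-1}\le Ct$, each of these two conditions fails with probability at most $Cc_0^2$. Fix an absolute $c_0>0$ so that $\theta$ is good with probability at least $1/2$.

For good $\theta$, the planar lattice $F_\theta\mathbb Z^2$ has determinant one and minimum at least $c_0$. A positively oriented Lagrange-reduced basis matrix $P_\theta$ therefore satisfies $\|P_\theta^{\pm1}\|\le C$. Set
$$H_\theta=P_\theta^{-1}F_\theta\in SL_2(\mathbb Z).$$
Then $\|H_\theta\|\le C\sigma$, and (iii) gives (a).

*Step 2: a counting estimate.* Let $\theta$ be good, $u=u_\theta$, and $t\ge1$. We claim that
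$$\sum_{Q\in\mathbb Z^{2\times2},\ 0<|Q|\le t}\frac1{|Qu|}\le Ct^3. \tag{6}$$
By (i), each matrix in the sum has $c_0t^{-3/2}\le|Qu|\le t$.

Let $N(s)$ count the $z\in\mathbb Z^2$ with $|z|\le t$ and $|\langle z,u\rangle|\le s$. For $s\ge1$, comparing areas gives $N(s)\le Cts$. By (i), the values $\langle z,u\rangle$ with $|z|\le t$ are $c_0(2t)^{-3/2}$-separated. Hence $N(s)\le Cst^{3/2}$ for $s\ge c_0t^{-3/2}$.

At most $N(s)^2$ matrices in the sum have $s/2<|Qu|\le s$. Summing over powers of two $s\in[c_0t^{-3/2},2t]$ bounds the left side of (6) by
$$C\sum_{s\le1}st^3+C\sum_{1<s\le2t}st^2\le Ct^3 .$$

*Step 3: a tail bound.* Fix a good $\theta$, and let $\varphi$ be uniform among good angles. Suppose $g(H_\theta,H_\varphi)\le t$. Then some integer matrix $Q$ with $0<|Q|\le t$ has $|F_\varphi QF_\theta^{-1}|\le Ct$. The upper right entry of this product is $\sigma^2\langle q_\varphi,Qu_\theta\rangle$. By (5), (6) and a union bound,
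$$\Pr\big(g(H_\theta,H_\varphi)\le t\big)\le2\sum_{0<|Q|\le t}\frac{Ct}{\sigma^2|Qu_\theta|}\le\frac{Ct^4}{\sigma^2}. \tag{7}$$
For $t<1$ the probability is zero. It follows that
$$\mathbb E\,g(H_\theta,H_\varphi)^{-2}\le\int_0^{\sqrt\sigma}\frac{2}{t^3}\cdot\frac{Ct^4}{\sigma^2}\,dt+\frac1\sigma\le\frac C\sigma. \tag{8}$$

*Step 4: deletion.* Sample $2n$ independent good angles. Choose the constants in (b) and (c) so that a given index violates each of them, against the other $2n-1$ indices, with probability at most $1/4$. This is possible by (7) with a union bound, and by (8) with Markov's inequality. In some outcome at least $n$ indices violate neither condition. Keep $n$ of them. ∎

The last lemma is a standard convex comparison.

**Lemma 8.** Let $p\le4$, let $\xi\in[-\varepsilon,\varepsilon]^p$ be a random vector with mean zero, and let $\gamma$ be a standard Gaussian vector in $\mathbb R^p$. Put $\beta=4\sqrt{\pi/2}$. Then $\mathbb Ef(\xi)\le\mathbb Ef(\beta\varepsilon\gamma)$ for every convex $f$.

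*Proof.* By convexity, $f(\xi)\le p^{-1}\sum_kf(p\xi_ke_k)$. The variable $p\xi_k$ has mean zero and lies in $[-4\varepsilon,4\varepsilon]$, so
$$\mathbb Ef(p\xi_ke_k)\le\tfrac12\big(f(4\varepsilon e_k)+f(-4\varepsilon e_k)\big).$$
Finally, $\pm4\varepsilon e_k=\mathbb E[\beta\varepsilon\gamma\mid\operatorname{sign}\gamma_k=\pm1]$. Apply Jensen's inequality. ∎

## 5. Reducing triangular matrices

The next result says that two lattices with a common nondecreasing profile are within distortion $Cn^2$.

**Proposition 9.** Let $\Delta=\operatorname{diag}(w_1,\dots,w_n)$ with $0<w_1\le\dots\le w_n$. Let $N,N'$ be real upper triangular matrices with unit diagonal. Then there is $U\in SL_n(\mathbb Z)$ such that
$$G=\Delta N'UN^{-1}\Delta^{-1}\qquad\text{satisfies}\qquad\|G\|,\ \|G^{-1}\|\le Cn .$$

*Proof.*

*Step 1: blocks.* Round each $w_i$ down to a power of two. This changes $\|G^{\pm1}\|$ by a factor of at most $2$.

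Partition $\{1,\dots,n\}$ into consecutive blocks of size one or two, so that $w$ is constant on each block and each value of $w$ has at most one singleton block. From now on, subscripts refer to blocks. Let $\omega_i$ be the weight on block $i$.

We may assume that the diagonal blocks of $N$ and $N'$ are identity matrices. To see this, round the off-diagonal entry in each diagonal block to the nearest integer. This gives a factorization $N=EN_0V$, where $V\in SL_n(\mathbb Z)$, the matrix $N_0$ has identity diagonal blocks, and $E$ is block diagonal with $\|E^{\pm1}\|\le2$. Factor $N'$ in the same way. The integer factors can be absorbed into $U$. The block diagonal factors commute with $\Delta$ and cost only a constant.

Let $\sigma=C_1n$, with $C_1$ a large constant chosen below. Assign distinct members $H_i$ of the family in Lemma 7 to the blocks of size two, and put $H_i=1$ on singletons. Let $H=\operatorname{diag}(H_i)$, so that $\|H^{\pm1}\|\le C\sigma$.

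*Step 2: a triangular system.* Put $A'=\Delta N'\Delta^{-1}$ and $A=\Delta N^{-1}\Delta^{-1}$. We will solve
$$A'ZA\,(I+X)=(I+Y)\,H. \tag{9}$$
Here $X,Y$ are real and strictly block upper triangular, and $Z$ is block upper triangular with
$$Z_{ii}=H_i,\qquad\text{all entries of }Z_{ij}\text{ in }(\omega_i/\omega_j)\mathbb Z\quad(i<j).$$
These conditions ensure that $U=\Delta^{-1}Z\Delta$ belongs to $SL_n(\mathbb Z)$. They allow any integer matrix as $Z_{ij}$, because $\omega_j/\omega_i$ is an integer.

Equation (9) says that $G=(I+Y)H(I+X)^{-1}$. It therefore suffices to find a solution with
$$\|X\|,\ \|Y\|\le1/2, \tag{10}$$
since then $\|G^{\pm1}\|\le3\|H^{\pm1}\|\le Cn$.

The diagonal blocks of (9) agree automatically. For $i<j$, the $(i,j)$ block reads
$$\sum_{i\le a\le b\le k\le j}A'_{ia}Z_{ab}A_{bk}(I+X)_{kj}=Y_{ij}H_j .$$
Separating the terms that contain $Z_{ij}$ or $X_{ij}$ gives
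$$Z_{ij}+H_iX_{ij}-Y_{ij}H_j=R_{ij}. \tag{11}$$
The matrix $R_{ij}$ depends only on $A$, $A'$, and blocks of $Z$ and $X$ strictly closer to the diagonal. So we can solve the equations (11) one at a time, in order of increasing $j-i$.

*Step 3: rounding.* Suppose first that both blocks are singletons. Let $Z_{ij}$ be a nearest point to $R_{ij}$ in $(\omega_i/\omega_j)\mathbb Z$, and set $X_{ij}=-Y_{ij}=(R_{ij}-Z_{ij})/2$. Then
$$|X_{ij}|=|Y_{ij}|\le\omega_i/(4\omega_j).$$
The weights of the singletons are distinct powers of two. Hence these entries have absolute sum at most $1/4$ in every row and column. They contribute at most $1/4$ to each of $\|X\|$ and $\|Y\|$.

For every other pair, choose $(X_{ij},Y_{ij})$ randomly by Lemma 6, and let $Z_{ij}$ be the integer matrix determined by (11). Conditionally on all earlier choices, $(X_{ij},Y_{ij})$ has mean zero. Its entries are bounded by the deterministic number
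$$\varepsilon_{ij}=4/g(H_i,H_j).$$
Let $\widetilde X,\widetilde Y$ be the parts of $X,Y$ formed by these blocks.

*Step 4: the total error.* Let $\Gamma$ have independent $N(0,\varepsilon_{ij}^2)$ entries in these blocks and zeros elsewhere, independently of all our choices.

Replace the blocks of $\widetilde X$ by those of $\beta\Gamma$, one at a time, from the last chosen to the first. At each replacement, condition on the earlier choices and on the Gaussian blocks already inserted. Lemma 8 shows that the expected operator norm does not decrease. The same argument applies to $\widetilde Y$. Thus
$$\mathbb E\|\widetilde X\|+\mathbb E\|\widetilde Y\|\le2\beta\,\mathbb E\|\Gamma\|.$$

By Lemma 7(a), (c) and the symmetry of $g$, the variances in each row and column of $\Gamma$ sum to at most $Cn/\sigma$. By (a) and (b), each variance is at most $C\sqrt n/\sigma$. So (2) gives
$$\mathbb E\|\Gamma\|\le C\Big(\sqrt{n/\sigma}+\sqrt{\sqrt n\,(\log n)/\sigma}\Big)\le C/\sqrt{C_1},$$
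with $C$ independent of $C_1$. For large $C_1$, some outcome has $\|\widetilde X\|+\|\widetilde Y\|\le1/4$. Together with the singleton estimate, this proves (10). ∎

## 6. The upper bounds

**Proof of Theorem 1.** Let $\Delta=\operatorname{diag}(r_1,\dots,r_n)$. By the QR decomposition, the basis from Proposition 5 can be written as
$$B=OE\Delta N. \tag{12}$$
Here $O$ is orthogonal, $N$ is upper triangular with unit diagonal, and $E=\operatorname{diag}(d_i/r_i)$ satisfies $\|E^{\pm1}\|\le\sqrt{2n}$.

Proposition 9 gives $U\in SL_n(\mathbb Z)$ such that $G=\Delta NU\Delta^{-1}$ has $\|G^{\pm1}\|\le Cn$. Therefore
$$T:=BU\Delta^{-1}=OEG\qquad\text{satisfies}\qquad\|T^{\pm1}\|\le Cn^{3/2}.$$
The basis $BU$ has the required property. ∎

**The bounds on $s_n$ and $\eta_n$.** For this basis, $b_i=r_iTe_i$ and $b_i^*=r_i^{-1}T^{-\mathsf T}e_i$. Hence $S(BU)\le\kappa(T)\le Cn^3$. The bound $\eta_n\le2n$ is Proposition 5.

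**The bound on $\tau_n$.** Let $\mathcal B$ be the Euclidean unit ball. By John's theorem, after applying a linear map to $K$ and $L$ we may assume $\mathcal B\subseteq K\subseteq\sqrt n\,\mathcal B$. With $T$ as above, put
$$P=(\sqrt n\,\|T\|)^{-1}\,T[-1,1]^n .$$
This parallelepiped has the required form, and $P\subseteq\mathcal B\subseteq\sqrt n\,\kappa(T)P$. Therefore $P\subseteq K\subseteq Cn^4P$.

**The bound on $\delta_n$.** Write bases of $L$ and $L'$ as in (12): $B=OE\Delta N$ and $B'=O'E'\Delta'N'$. Apply Proposition 9 to $\Delta,N,N'$. The map
$$B'UB^{-1}=O'E'(\Delta'\Delta^{-1})\,G\,E^{-1}O^{-1}$$
takes $L$ onto $L'$. Hence
$$D(L,L')\le Cn^4\max_i\frac{r_i'}{r_i}\cdot\max_i\frac{r_i}{r_i'}. \tag{13}$$

It remains to show that $r_i\le\lambda_i(L)\le C\sqrt n\,r_i$, since (13) then gives $D\le Cn^5m$. Choose $a$ with $\operatorname{rank}L_{a-1}<i\le\operatorname{rank}L_a$.

Among any $i$ independent lattice vectors, one lies in $L_b\setminus L_{b-1}$ for some $b\ge a$. Its image in the semistable lattice $L_b/L_{b-1}$ is nonzero, so it has length at least $r_i$. This is the lower bound. For the upper bound, (3) gives
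$$\lambda_i(L)^2\le4\mu(L_a)^2\le4\sum_{b\le a}\mu(L_b/L_{b-1})^2\le Cn\,r_i^2.\qquad∎$$

## 7. The lower bounds

**Proposition 10.** There is a lattice $L\subset\mathbb R^n$ of determinant one with $\lambda_1(L),\lambda_1(L^*)\ge c\sqrt n$, such that every basis satisfies $\sum_i|b_i||b_i^*|\ge cn^3$.

*Proof.* Normalize Haar measure on $SL_n(\mathbb R)$ by
$$\nu(\Omega)=n\operatorname{vol}\{tB:B\in\Omega,\ 0<t\le1\}.$$
We use three classical facts.

- The space $SL_n(\mathbb R)/SL_n(\mathbb Z)$ has measure $\zeta(2)\cdots\zeta(n)\ge1$ [Sie].
- For a Haar-random lattice, the expected number of nonzero points in a measurable set equals the volume of the set [Sie]. Duality preserves this distribution.
- Write the singular values as $e^{h_1}\ge\dots\ge e^{h_n}$, with $\sum h_i=0$. By the Jacobian of the singular value decomposition [ER], the image of $\nu$ has density
$$2^{-n-1}v_n^2\prod_{i<j}2\sinh(h_i-h_j)$$
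with respect to $dh_1\cdots dh_{n-1}$, where $v_n=\prod_{k=1}^n\operatorname{area}(S^{k-1})$.

Since $\operatorname{area}(S^{k-1})\le(C/k)^{k/2}$, we have $v_n\le(C/n)^{n^2/4}$.

Let $\rho$ be the radius of the ball of volume $1/4$. Then $\rho\ge\max(1/4,c\sqrt n)$. The set $\mathcal G$ of lattices with $\lambda_1(L),\lambda_1(L^*)\ge\rho$ has probability at least $1/2$.

Suppose $1\le s\le n^2$, and every lattice in $\mathcal G$ has a basis with $\sum_i|b_i||b_i^*|\le ns$. We show that $s\ge cn^2$. This suffices, because the sum is always at least $n$.

Let $\Omega$ be the set of $B\in SL_n(\mathbb R)$ with $\sum_i|b_i||b_i^*|\le ns$ and all $|b_i|,|b_i^*|\ge1/4$. Its image in the space of lattices contains $\mathcal G$, so $\nu(\Omega)\ge1/2$.

For $B\in\Omega$, all $|b_i|$ and $|b_i^*|$ lie in $[1/4,4n^3]$. Choose powers of two $t_i$ with $t_i^2|b_i|/|b_i^*|\in[1/2,2]$. Right multiplication by $\operatorname{diag}(t_i)/(\prod t_i)^{1/n}$ moves $B$ into
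$$\Omega'=\{B\in SL_n(\mathbb R):|B|\,|B^{-1}|\le2ns\}.$$
At most $(C\log n)^n$ diagonal matrices occur. Since $\nu$ is right invariant, $\nu(\Omega)\le C^{n^2}\nu(\Omega')$.

On $\Omega'$ we have $|h_i|\le\log(2n^3)$. Also $e^{h_i}\le|B|/\sqrt i$ and $e^{-h_{n+1-i}}\le|B^{-1}|/\sqrt i$. Using $\sum_{i\le n/2}(n+1-2i)\le n^2/4$, we get
$$\prod_{i<j}2\sinh(h_i-h_j)\le\prod_{i\le n/2}\Big(\frac{2ns}{i}\Big)^{n+1-2i}\le(2s)^{n^2/4}\Big(\frac{n^n}{n!}\Big)^n\le(Cs)^{n^2/4}.$$
Combining these estimates gives $1/2\le(Cs/n^2)^{n^2/4}$. Hence $s\ge cn^2$. ∎

**The lower bounds in Theorem 2.** Let $L$ be this lattice. Every basis has $S(B)\ge cn^2$, and
$$\eta(B)\ge d_1/d_n=|b_1||b_n^*|\ge cn .$$

By (1), $\lambda_n(L)\le n/\lambda_1(L^*)\le C\lambda_1(L)$, so $m(\mathbb Z^n,L)\le C$. On the other hand, $\kappa(B)\ge S(B)$ for every basis, so $D(\mathbb Z^n,L)\ge cn^2$.

Finally, suppose $P\subseteq\mathcal B\subseteq\tau P$, where $P=\sum_i[-t_i,t_i]b_i$. Averaging the squared norm over the vertices of $P$ gives $\sum_i t_i^2|b_i|^2\le1$. The second inclusion gives $|b_i^*|\le\tau t_i$. Thus
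$$cn^3\le\sum_i|b_i||b_i^*|\le\tau\sum_it_i|b_i|\le\tau\sqrt n .$$
This completes the proof of Theorem 2. ∎

## 8. The algorithm

We prove Theorem 3 by replacing Lemmas 4 and 7 with explicit versions that have weaker exponents.

**Step 1: a basis with $\eta(B)\le4n^2$.** A Hermite–Korkine–Zolotarev (HKZ) basis of $M$ has $d_i=\lambda_1(M/\langle b_1,\dots,b_{i-1}\rangle)$ for every $i$. It can be computed in polynomial time with a shortest-vector oracle.

Call a lattice $M$ of rank at most $n$ *admissible* if $\lambda_1(M),\lambda_1(M^*)\ge1/2$. Both minima are then at most $2n$, since their product is at most $n$. We recursively find a profile of $M$ in $[1/(2n),2n]$. Rank one is clear. Otherwise there are three cases.

1. If $\lambda_1(M)\ge1$, split off a shortest vector $v$. Every vector of $M/\mathbb Zv$ has a lift whose component along $v$ is at most $|v|/2$. So $\lambda_1(M/\mathbb Zv)\ge\sqrt3/2$. The dual of this quotient lies in $M^*$, so the quotient is admissible.
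2. If $\lambda_1(M^*)\ge1$, apply case 1 to $M^*$.
3. Otherwise, an HKZ profile has $d_1<1$ and $\max_i d_i\ge1/\lambda_1(M^*)>1$. Let $i$ be the first index with $d_i\ge1$, and put $M'=\langle b_1,\dots,b_{i-1}\rangle$. Then $\lambda_1(M'^*)\ge1$ and $\lambda_1(M/M')\ge1$. Since $M'\subset M$ and $(M/M')^*\subset M^*$, both $M'$ and $M/M'$ are admissible. Recurse on both.

For a general lattice $L$, cut an HKZ profile before each entry that exceeds all earlier entries. Each resulting subquotient $M$ has a first entry $\rho$ that is its largest, and $\lambda_1(M)=\rho$. Thus $\rho^{-1}M$ is admissible. The values $\rho$ increase from piece to piece, so the final basis has $\eta(B)\le4n^2$.

There are fewer than $n$ splits. Each inserts a sublattice of $L$ belonging to the final flag. Its determinant is a product of final Gram–Schmidt lengths, each at most $2n$ times the length of the longest input vector. LLL reduction therefore keeps the encoding lengths polynomial, as in [RR, §5].

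**Step 2: an explicit family.** Put $t=6n$, $a_i=3t(n+i)$ for $1\le i\le n$, and
$$H_i=\begin{pmatrix}1+a_i^2&a_i\\a_i&1\end{pmatrix}.$$
Then $\|H_i\|\le Cn^4$. We claim that $g(1,H_i)>t$, and $g(H_i,H_j)>t$ for $i\ne j$. Write $a=a_i$ and $a'=a_j$. Both exceed $6t$, their ratio lies in $[1/2,2]$, and $|a-a'|\ge3t$.

If $H_i$ maps $(x,y)$ to $(x',y')$, then $y'=ax+y$ and $x'=x+ay'$. If all four are integers of absolute value at most $t$, then $x=y'=0$, and hence $y=0$. This proves the first claim.

Now suppose $PH_i=H_jQ$, where $P,Q$ have integer entries $p_1,\dots,p_4$ and $q_1,\dots,q_4$, listed by rows, of absolute value at most $t$. The lower left entry of the equation gives $|p_3|(1+a^2)\le t(a+a'+1)$, so $p_3=0$. Similarly, the upper right entry gives $q_2=0$. The lower right and off-diagonal entries now give
$$q_4=p_4,\qquad p_2=a'p_4-ap_1,\qquad q_3=ap_4-a'q_1 .$$
Substituting into the upper left entry gives $q_1=p_1$. Consequently,
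$$p_2+q_3=(a+a')(p_4-p_1),\qquad p_2-q_3=(a'-a)(p_4+p_1).$$
The left sides are at most $2t$ in absolute value. Thus $p_1=p_4=0$, and $Q=0$. This proves the second claim.

**Step 3: deterministic rounding.** Write the basis from Step 1 as $B=OE\Delta N$, where $w_i$ is the least power of two that is at least $\max_{k\le i}d_k$. Then $\kappa(E)\le8n^2$, and $N$ is rational.

Run the proof of Proposition 9 with the family from Step 2. In place of each random choice, use a shortest solution of (4). Finding it is a closest-vector problem of rank at most four, which takes polynomial time.

Each such solution has norm at most $2/t$, and there are fewer than $n^2/2$ of them. Hence $|\widetilde X|,|\widetilde Y|<1/4$, and (10) holds. We obtain $\|G^{\pm1}\|\le Cn^4$, and so $S(BU)\le\kappa(EG)\le Cn^{10}$.

All numbers have polynomial encoding length. Indeed, $R_{ij}$ is an affine function of earlier blocks of $X$, whose coefficients have a fixed common denominator of polynomial length. The new blocks are $\Phi^{\mathsf T}(\Phi\Phi^{\mathsf T})^{-1}(R_{ij}-Z_{ij})$. So each of the at most $n^2$ steps adds polynomially many bits to the common denominator. The magnitudes are controlled by (9) and (10).

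**Step 4: distortion.** The oracle can be implemented deterministically in time $2^{O(n)}$ times a polynomial [MV]. For bases $B,B'$ of $L,L'$ sorted by length, [BDS, §1.1] shows that
$$\kappa(B'B^{-1})\le n^2S(B)^2S(B')^2\,m(L,L').$$
Since $m\le D$, the map $B'B^{-1}$ has the required distortion. ∎

## References

[Ban] W. Banaszczyk, New bounds in some transference theorems in the geometry of numbers, *Math. Ann.* 296 (1993).

[BDS] H. Bennett, D. Dadush, N. Stephens-Davidowitz, On the lattice distortion problem, ESA 2016; arXiv:1605.03613.

[BH] S. L. Berg, M. Henk, On a discrete John-type theorem, arXiv:1904.05280.

[BvH] A. Bandeira, R. van Handel, Sharp nonasymptotic bounds on the norm of random matrices with independent entries, *Ann. Probab.* 44 (2016).

[ER] A. Edelman, N. R. Rao, Random matrix theory, *Acta Numerica* 14 (2005).

[GN] N. Gama, P. Q. Nguyen, Finding short lattice vectors within Mordell's inequality, STOC 2008.

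[Gra] D. Grayson, Reduction theory using semistability, *Comment. Math. Helv.* 59 (1984).

[HL] J. Håstad, J. C. Lagarias, Simultaneously good bases of a lattice and its reciprocal lattice, *Math. Ann.* 287 (1990).

[KL] B. Klartag, J. Lehec, Affirmative resolution of Bourgain's slicing problem using Guan's bound, *Geom. Funct. Anal.* (2025).

[Li] J. Li, On the smallest ratio problem of lattice bases, ISSAC 2021.

[LLS] J. C. Lagarias, H. W. Lenstra, C. P. Schnorr, Korkin–Zolotarev bases and successive minima of a lattice and its reciprocal lattice, *Combinatorica* 10 (1990).

[LRR] B. Letwin, V. Reis, T. Rothvoss, Strongly log-concave measures and lattices, arXiv:2610.29238.

[MV] D. Micciancio, P. Voulgaris, A deterministic single exponential time algorithm for most lattice problems based on Voronoi cell computations, *SIAM J. Comput.* 42 (2013).

[RR] V. Reis, T. Rothvoss, The subspace flatness conjecture and faster integer programming, FOCS 2023; arXiv:2303.14605.

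[RS] O. Regev, N. Stephens-Davidowitz, A reverse Minkowski theorem, *Ann. of Math.* 199 (2024).

[Sey] M. Seysen, Simultaneous reduction of a lattice basis and its reciprocal basis, *Combinatorica* 13 (1993).

[Sie] C. L. Siegel, A mean value theorem in geometry of numbers, *Ann. of Math.* 46 (1945).

[Sol] D. Solunov, Improved bounds for a discrete John-type theorem, arXiv:2607.08937.

[Stu] U. Stuhler, Eine Bemerkung zur Reduktionstheorie quadratischer Formen, *Arch. Math.* 27 (1976).

[TV] T. Tao, V. Vu, John-type theorems for generalized arithmetic progressions and iterated sumsets, *Adv. Math.* 219 (2008).

[vHK] P. van Hintum, P. Keevash, Sharp bounds for the Tao–Vu discrete John's theorem, arXiv:2309.12386.
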